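\documentclass[aps,prl,onecolumn]{revtex4-1}
\usepackage{amsmath,amssymb}
\newcommand{\Er}{E_{\rm res}}
\newcommand{\Os}{O^{*}}

\begin{document}
\title{Quantum Annealing of Ising Spin Glasses Is Slower than Any Power Law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quantum Monte Carlo simulations suggest that a physical quantum annealer offers no speedup on two-dimensional spin glasses [B. Heim {\it et al.}, Science 348, 215 (2015)], while later experiments find a residual energy that falls as a power of the annealing time $t_a$. We analyze the Schr\"odinger dynamics itself, for uniform or Gaussian couplings in any dimension $d\ge2$. For the usual monotone schedules we prove that the final residual energy per spin of a large system is at least $\exp[-c(\ln t_a)^{\gamma}]$ with $\gamma<1$, so that no power law can persist. The proof makes no adiabatic approximation and no assumption about the critical point or the glass phase. It also shows that the time to solution of typical instances is superpolynomial, even with fast anneals and restarts. On planar lattices quantum annealing is therefore superpolynomially slower than a classical algorithm, for both exact and approximate optimization.
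\end{abstract}
\maketitle

Any annealing method is judged by how quickly its answers improve when it is given more time. Since the introduction of simulated annealing (SA) \cite{kirk}, the standard test has been the Ising spin glass
\begin{equation}
H_c=-\sum_{\langle ij\rangle}J_{ij}s_is_j ,\qquad s_i=\pm1 .
\end{equation}
The figure of merit is the residual energy $\Er=E-E_0$ of the output above the ground state. Quantum annealing (QA) \cite{kn,farhi} evolves the spins for a time $t_a$ under
\begin{equation}
H_q(t)=-\sum_{\langle ij\rangle}J_{ij}\sigma^z_i\sigma^z_j-\Gamma(t)\sum_i\sigma_i^x ,
\label{eq:Hq}
\end{equation}
lowers $\Gamma$ to zero, and measures every $\sigma_i^z$.

Santoro {\it et al.} \cite{santoro} found that a quantum Monte Carlo (QMC) version of QA beats SA on the square lattice with couplings uniform in $(-2,2)$. Heim, R{\o}nnow, Isakov and Troyer \cite{heim} traced this advantage to the discretization of imaginary time and to the selection of the best time slice. Their data support the expectation \cite{katz} that QA gives no speedup in two dimensions. QMC dynamics need not reproduce real-time dynamics, however \cite{bando}, and experiments have since been more encouraging. Coherent QA of three-dimensional spin glasses shows a power-law decay of $\Er$, which has been compared with Kibble--Zurek scaling \cite{king}. A scaling advantage in approximate optimization has been reported \cite{bauza}. On a square lattice with uniform couplings, a decay close to $t_a^{-0.82}$ has been observed before decoherence sets in \cite{xie}.

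There are physical arguments for a much slower decay at long times. They rest on cascades of Landau--Zener transitions \cite{santoro,knysh}, on avoided crossings at weak field \cite{amin,akr}, and, for random ferromagnets, on strong-disorder scaling \cite{dz,caneva,kovacs}. The critical gap of the two-dimensional glass has been studied numerically \cite{bernaschi,brodoloni}. None of this proves that QA fails on a spin glass. Even a rigorous gap estimate would not, because a system that leaves its ground state can return to it, and such diabatic paths can be very efficient \cite{somma,muthu}. Rigorous light-cone arguments do cover diabatic evolution \cite{moosavian,braida}, but they lose their force once $t_a$ exceeds the diameter of the system.

Here we bound the final state of the exact dynamics. We take a hypercubic lattice of $N=L^d$ spins, $d\ge2$, with free or periodic boundaries. The couplings are independent, with a common density that is at least $f_0>0$ on $(-2,2)$. This includes the ensemble of Refs.~\cite{santoro,heim} and Gaussian couplings. By a change of units, any other interval around zero would do. The initial state and the schedule do not depend on the couplings. The field $\Gamma(t)$ is nonincreasing and integrable, and ends with a ramp of fixed shape,
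\begin{equation}
\Gamma(t)=s^p g(s)\quad\text{for}\quad s=1-t/t_a\le s_0 .
\label{eq:schedule}
\end{equation}
Here $s_0>0$, $p\ge1$ is an integer, and $g$ is a positive $C^2$ function on $[0,s_0]$. Before this ramp the schedule may pause, slow down at the critical point, or be optimized separately for every $t_a$ and $L$. The linear schedule is included. So is linear interpolation between the driver and $H_c$, which becomes $\Gamma=(1-s)^{-1/2}-1$ after a change of the time variable.

\medskip
\noindent{\bf Theorem.} {\it There is a constant $c$, depending only on $d,f_0,s_0,p$ and $g$, such that for all $t_a>0$ and $L\ge\max(3,\ln t_a)$,
\begin{equation}
\Pr\big[\Er\le N\delta\big]\le e^{-N\delta},\qquad
\delta=\exp\!\big[-c\,\ln^{\gamma}(t_a+2)\big],\qquad
\gamma=1-\frac1{2d(d+1)} .
\label{eq:main}
\end{equation}
The probability is over the couplings and the final measurement.}
\medskip

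On the square lattice $\gamma=11/12$. To our knowledge this is the first proof that the final residual energy of coherent QA on these spin glasses decays more slowly than every power of $t_a$.

The difficulty is that we cannot solve the dynamics at $\Gamma$ of order one, so the rest of the lattice might steer any given cluster into any state. We therefore compare two instances that differ by a tiny change of one coupling. In certain rare regions the early evolution cannot resolve this change. The late evolution acts as a Landau--Zener--St\"uckelberg interferometer \cite{lzs} and resolves it perfectly. To end correctly, the two instances would have to enter the late stage in orthogonal states, and so the region fails about half the time or more.

\paragraph{Rare Regions as Traps:}
Let $t_a$ be large, and put
\[
\ell=\big\lfloor(\ln t_a)^{1/(2d(d+1))}\big\rfloor,\qquad k=\ell^d,\qquad n=2k .
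\]
A trap $G=A\cup B\cup C$ consists of three clusters next to a reference site $o$ at the origin. They are the dimers $A=\{(-1,0),(-1,1)\}$ and $B=\{(0,1),(0,2)\}$, with any further coordinates zero, and the cube $C=\{1,\dots,\ell\}\times\{0,\dots,\ell-1\}^{d-1}$:
\[
\begin{array}{ccccc}
\cdot&B&C&C&\cdots\\
A&B&C&C&\cdots\\
A&o&C&C&\cdots
\end{array}
\]
The shell $Z$ is the set of sites outside $G$ within lattice distance $n$ of it. We enclose the trap in a box $\Lambda$ of side $10k$ that contains all sites within distance $2n+1$ of $G$.

Bonds that leave a cluster are called weak, and the other $n_b=\Theta(k^d)$ bonds of $\Lambda$ are called strong. Number the strong bonds $e=1,\dots,n_b$, beginning with those inside $B$ and $A$. We require each to lie within $5^{-n_b}$ of $J^*_e=1+4^{-e}$. In particular the dimer couplings are close to $J_B^*=5/4$ and $J_A^*=17/16$. Every nonempty signed sum of distinct strong couplings then obeys
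\begin{equation}
\Big|\sum\pm J_e\Big|\ge\tfrac23\,4^{-n_b}-n_b5^{-n_b}\ge\tfrac12\,4^{-n_b}.
\label{eq:nonres}
\end{equation}
The weak bonds depend on a small field scale $\lambda$, fixed below. The bonds from $o$ to $A$, $B$ and $C$ have target values $\lambda^2$, $2\lambda^2$ and $-\lambda^2/2$. The bond from $(0,1)\in B$ to $(1,1)\in C$ has target $\lambda^2$, and all other weak bonds have target zero. We require each to lie within $\lambda^3$ of its target.

Write $\lambda=g(0)\varepsilon^p$ and measure time backwards from the end by $y=s/\varepsilon$. Then $\Gamma=\lambda u(y)$ with $u(y)=y^pg(\varepsilon y)/g(0)$. For an internally aligned cluster $X$, let $\tau^z_X$ be its orientation relative to $o$, and let $\tau^x_X$ flip it. At leading order its tunneling amplitude is $\mu_X\Gamma^{|X|}$, where
\begin{equation}
\mu_X=\sum_{\text{orderings of }X}\ \prod_{q=1}^{|X|-1}\frac1{E_q}
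\label{eq:mu}
\end{equation}
and $E_q$ is the strong-bond cost of flipping the first $q$ spins. Thus $\mu_A=1/J_A$, $\mu_B=1/J_B$ and $\ln\mu_C=O(k\ln k)$. Apart from the very slow tunneling of $C$, the trap will be governed by $\lambda^2D(y)$, with
\begin{equation}
D=-\Delta_A\tau_A^x-\Delta_B\tau_B^x-\tau_A^z-(2+\tau_C^z)\tau_B^z+\tfrac12\tau_C^z,
\qquad \Delta_X=y^{2p}/J_X^* .
\label{eq:D}
\end{equation}
Between the ground states of the sectors $\tau^z_C=+1$ and $\tau^z_C=-1$, the energy and the mean of $\tau_A^z\tau_B^z$ differ by
\begin{equation}
F(y)=1-\sqrt{\Delta_B^2+9}+\sqrt{\Delta_B^2+1},\qquad
v(y)=\frac1{\sqrt{\Delta_A^2+1}}\bigg[\frac3{\sqrt{\Delta_B^2+9}}-\frac1{\sqrt{\Delta_B^2+1}}\bigg].
\end{equation}
For $y>0$ we have $v>0$ and $F'>0$. Since $F$ rises from $-1$ to $1$, it has a single zero $y_*$. This is a weak-field crossing of the kind described in Refs.~\cite{amin,akr}.

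Let $\kappa>0$ be the matrix element of $\tau_C^x$ between the two ground states at $y_*$, and let $\mu_C^*$ be $\mu_C$ at the couplings $J_e^*$. We define $\varepsilon$, and with it $\lambda$, by
\begin{equation}
t_a\,\varepsilon\,\lambda^{2k-2}\big(\kappa\,\mu_C^*\,y_*^{pk}\big)^2=\frac{\ln2}{2\pi}F'(y_*).
\label{eq:tune}
\end{equation}
This makes the Landau--Zener probability one half. With $\Omega=t_a\varepsilon\lambda^2$, and since $\ln t_a\sim k^{2d+2}$, it gives
\begin{equation}
\ln(1/\lambda)\sim\tfrac12k^{2d+1},\qquad \Omega^{1/2}\lambda^{k-2}=e^{O(k\ln k)} .
\label{eq:scales}
\end{equation}

\paragraph{Effects of a Single Coupling:}
Choose a constant $M\ge y_*+2$ and split the anneal at $y=M$, that is, at $t_1=t_a(1-M\varepsilon)$. Let $V=\sigma^z_{(-1,1)}\sigma^z_{(0,1)}$ be the bond between the dimers. We add $x\eta$ to its coupling, where $x\in\{0,1\}$ and
\begin{equation}
\eta=\frac{\xi}{t_a\varepsilon}=\frac{\xi\lambda^2}{\Omega},\qquad \xi=\pi\Big/\int_{y_*}^Mv\,dy .
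\label{eq:eta}
\end{equation}
Note that $\xi$ is bounded uniformly in $M$, and that $\eta\ll\lambda^3$.

Call the trap correct if all its spins are parallel to $o$, and wrong otherwise. Let $P$ project onto the correct configurations. For either $x$, correcting a wrong trap lowers $H_c$ by at least $\lambda^2/2$, whatever the other spins are. Indeed, a broken strong bond in $G$ costs an energy of order one. If none is broken, the gain is at least $\lambda^2-O(k\lambda^3)$, because $D(0)$ has its minimum at $\tau^z_A=\tau^z_B=\tau^z_C=1$, with gap one.

The next three lemmas are proved in the Supplementary Material. In them $H_q$ refers to $x=0$, and $H_\Lambda$ is the part of $H_q$ inside $\Lambda$. The symbol $o(1)$ refers to $t_a\to\infty$ at fixed $M$, uniformly in $L$, in the admissible couplings and in the early part of the schedule. We may take $\Gamma$ to be bounded, continuous and piecewise $C^1$, since these uniform bounds extend to the general case by approximation in $L^1$.

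\medskip
\noindent{\bf Lemma 1 (early stage).} {\it For $t\le t_1$ there is a Hermitian $Y(t)$ on $A\cup B$, with $\|\eta Y\|=o(1)$, such that $\Theta=e^{-ix\eta Y}$ satisfies
\[
\Theta(H_q-x\eta V)\Theta^\dagger+i\dot\Theta\Theta^\dagger=H_q+R,\qquad \int_0^{t_1}\|R\|\,dt\le \frac{c_1}M+o(1).
\]
The operator $R$ acts only in $\Lambda$, and $c_1$ does not depend on $M$.}

\medskip
\noindent{\bf Lemma 2 (late stage).} {\it For $t\ge t_1$ there is a unitary $Q(t)$ on the interior of $\Lambda$, with $Q(t_a)=1$, such that
\[
Q(H_\Lambda-x\eta V)Q^\dagger+i\dot QQ^\dagger=H_{\rm out}+H_G-x\eta V+R,\qquad\int_{t_1}^{t_a}\|R\|\,dt=o(1).
\]
Here $H_{\rm out}$ acts only on $\Lambda\setminus G$ and $H_G$ only on $G\cup Z$. Both are independent of $x$ and commute with $\sigma^z_i$ for all $i\in Z$. The unitary $Q$ is a product of exponentials of anti-Hermitian operators whose norms sum to $o(1)$.}

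\medskip
\noindent{\bf Lemma 3 (interference).} {\it Let $W(x)$ be the evolution from $t_1$ to $t_a$ generated by $H_G-x\eta V$. Then
\[
\Big\|\tfrac12\sum_{x=0,1}W(x)^\dagger PW(x)\Big\|=\tfrac12+o(1).
\]}

Lemma 3 is an operator bound. It holds for every state entering the late stage, however excited or entangled.

\paragraph{Quantum Annealing of the Full Lattice:}
The errors $R$ are small for one trap, but their sum over the lattice is large. We control them with the fault-path expansion from the theory of fault tolerance \cite{tb,agp}.

\medskip
\noindent{\bf Lemma 4.} {\it Take $m$ disjoint boxes and independent fair bits $x_1,\dots,x_m$. Let a state $\psi$ evolve under $\hat H(t)+\sum_j[h_j(t)+R_j(t)]$, and then measure projectors $P_j$. Assume the following.
\begin{enumerate}
\item[(a)] $\psi$ and $\hat H$ do not depend on the bits. The operators $h_j$, $R_j$ and $P_j$ act in box $j$ and depend on no bit other than $x_j$.
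\item[(b)] $h_j(t)=0$ for $t<t_1$, and $[h_j(t),\hat H(t')]=0$ for all $t,t'\ge t_1$.
\item[(c)] $\int\|R_j\|\,dt\le\ln1.1$.
\item[(d)] The evolution $W_j$ generated by $h_j$ obeys $\|\frac12\sum_{x_j}W_j^\dagger P_jW_j\|\le3/5$.
\end{enumerate}
Then the number $n_w$ of outcomes $P_j=0$ satisfies $\mathbb E\,10^{-n_w}\le0.81^m$.}

\medskip
\noindent{\it Proof.} Expand the evolution $U$ as a Dyson series in the $R_j$. Let $U_{\mathcal F}$ collect the terms in which the set of indices $j$ that occur is exactly $\mathcal F$. By (c), $\|U_{\mathcal F}\|\le(e^{\ln 1.1}-1)^{|\mathcal F|}=0.1^{|\mathcal F|}$. For $j\notin\mathcal F$, the operator $h_j$ commutes with all the other operators that act after $t_1$ in these terms. Hence
\[
U_{\mathcal F}=\Big(\prod_{j\notin\mathcal F}W_j\Big)\tilde U_{\mathcal F},
\]
where $\tilde U_{\mathcal F}$ depends only on the bits in $\mathcal F$. The observable $10^{-n_w}$ is $K=\prod_jK_j$ with $K_j=0.1+0.9P_j$. Bound $K_j\le1$ for $j\in\mathcal F$ and average over the other bits. By (d) each contributes a factor of at most $0.64$, so
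\[
\mathbb E\,\|K^{1/2}U_{\mathcal F}\psi\|^2\le0.64^{\,m-|\mathcal F|}\,0.01^{|\mathcal F|}.
\]
Minkowski's inequality gives $(\mathbb E\|K^{1/2}U\psi\|^2)^{1/2}\le\sum_{\mathcal F}0.8^{m-|\mathcal F|}0.1^{|\mathcal F|}=0.9^m$. \hfill$\square$

\medskip
\noindent{\it Proof of the theorem.} Fix $M$ so that $c_1/M\le1/20$, and first let $t_a$ exceed a large constant $t_0$. The lattice contains $N_\Lambda\ge N/(20k)^d$ disjoint translates of $\Lambda$.

Let $\rho$ be the product, over the bonds of $\Lambda$, of $f_0$ times the length of the allowed interval. The law of the couplings in a box dominates $\rho$ times the uniform law on these intervals. The same holds after the shift by $\eta$, and hence for the equal mixture of the two uniform laws. We can therefore generate the disorder as follows. Mark each box independently with probability $\rho$. In a marked box, draw the couplings uniformly from their intervals and add $x_j\eta$ to the bond $V$, with a fair bit $x_j$. In unmarked boxes use the remaining part of the law. The bits are thus part of the original disorder, and no noise has been added.

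Condition on everything except the bits, and let $m$ boxes be marked. Use the frame $\prod_j\Theta_j$ before $t_1$ and the frame $\prod_jQ_j$ afterwards. These unitaries act in box interiors, so they leave the bonds between boxes unchanged. Lemmas 1 and 2 then give a Hamiltonian of the form required in Lemma 4. Before $t_1$ we have $\hat H=H_q$. After $t_1$ we take $h_j=H_{G_j}-x_j\eta V_j$, while $\hat H$ consists of the operators $H_{\rm out}$ and all terms not contained in a marked box. This $\hat H$ acts trivially on $G_j$, and both it and $h_j$ are diagonal on $Z_j$, which gives (b).

The changes of frame at $t=0$ and $t=t_1$ are products over boxes of exponentials with small generators. We count them as further terms $R_j$, acting in inserted time intervals in which $\hat H=h_j=0$. In total $\int\|R_j\|dt\le1/20+o(1)$, which gives (c). Lemma 3 gives (d).

Averaging Lemma 4 over the marks, we find $\mathbb E\,10^{-n_w}\le e^{-0.19\rho N_\Lambda}$. By Markov's inequality,
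\begin{equation}
\Pr\big[n_w\le\rho N_\Lambda/30\big]\le e^{-\rho N_\Lambda/10}.
\label{eq:count}
\end{equation}
The wrong traps can all be corrected at once, so $\Er\ge\lambda^2n_w/2$. Hence the inequality in (\ref{eq:main}) holds for every $\delta\le\lambda^2\rho/[60(20k)^d]$. There are only $O(k^{1-1/d})$ weak bonds, and therefore
\[
\ln\frac{60(20k)^d}{\lambda^2\rho}=O(n_b^2)+O(k^{1-1/d})\ln\frac1\lambda=O\big(k^{2d+2-1/d}\big)=O\big(\ln^\gamma t_a\big).
\]
This is the origin of $\gamma<1$. The tunneling time of a trap is set by its volume, while its rarity is set mainly by its surface.

For $t_a\le t_0$ use boxes of side three and a small constant $b\le\ln(1.1)/(4dt_0)$. In a marked box, draw one bond of the central spin from $[2db,(2d+1)b]$ and its other bonds from $[0,b]$, and multiply them all by $(-1)^{x_j}$. The marking probability $\rho$ is now a positive constant. Apply Lemma 4 with these bonds as $R_j$, with $h_j=0$, and with $P_j$ testing whether the largest bond is satisfied. The two projectors $P_j$ sum to one, so (d) holds. Each violation costs at least $2b$. Equation (\ref{eq:count}) follows as before, and gives the theorem after increasing $c$. \hfill$\square$

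\paragraph{Quantum Annealing as an Optimization Method:}
The theorem implies that the mean residual energy per spin is at least $\delta(1-e^{-N\delta})\ge\delta^2/2$. Reaching a small residual energy $\epsilon$ per spin in the limit of large $N$ thus requires
\begin{equation}
t_a\ge\exp\!\big[c'(\ln1/\epsilon)^{1/\gamma}\big]
\label{eq:approx}
\end{equation}
for some $c'>0$. Keeping the best of many runs does not help. By the union bound, the best of $e^{N\delta/2}$ runs still has $\Er>N\delta$, except with probability $e^{-N\delta/2}$.

For exact optimization, let $N$ be large and take any $t_a\le\exp[c'(\ln N)^{1/\gamma}]$, with $c'$ small enough that $\delta\ge N^{-1/2}$. The disorder-averaged probability of finding a ground state is then at most $e^{-\sqrt N}$. For all but a fraction $e^{-\sqrt N/2}$ of the instances it is at most $e^{-\sqrt N/2}$. Whichever annealing time is chosen for size $N$, the time to solution of a typical instance is therefore at least $\exp[c'(\ln N)^{1/\gamma}]$, restarts included.

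On a planar lattice, minimum-weight matching finds a ground state in polynomial time \cite{bieche,barahona}. Its importance as a benchmark for QA was stressed in Ref.~\cite{mandra}. Applied separately to blocks of side $b$, it leaves a residual energy of at most twice the sum of $|J_{ij}|$ over the bonds between blocks. For uniform or Gaussian couplings this is $O(N/b)$ on average. A classical computer thus reaches accuracy $\epsilon$ with work per spin polynomial in $1/\epsilon$. Since $1/\gamma=12/11>1$, QA is superpolynomially slower on both tasks.

\paragraph{Discussion and Outlook:}
Reference \cite{heim} found no sign of quantum speedup in two-dimensional spin glasses, using a stochastic model of the annealer. For the same ensemble we have proved that the unitary dynamics has no speedup over the best classical algorithms, and in fact suffers a superpolynomial slowdown. The bound (\ref{eq:main}) holds in every $d\ge2$. For these couplings and schedules, an observed power law can only be a transient or a finite-size effect, even on a perfectly coherent device. Neither slowing down at the critical point nor smoothing the end of the ramp to any fixed order changes this.

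The result is asymptotic. Our constants are very large, and the theorem does not locate the crossover or conflict with the data of Refs.~\cite{king,bauza,xie}. We do not expect $\gamma$ to be optimal, and the true decay may be logarithmic \cite{santoro}. The theorem also does not rank QA against SA, whose residual energy is itself believed to decay logarithmically \cite{hf}. Discrete couplings, thermal baths, and nonmonotone or instance-dependent schedules are not covered. For the disorder considered here, a transverse-field annealer can scale polynomially only by going beyond the closed-system schedules of Eq.~(\ref{eq:schedule}) and a fixed initial state.

\section*{Supplementary Material}

We write $\Os(f)$ for a quantity bounded by $\exp[O(k^{2d})]\,f$, with constants that may depend on $M$. By Eq.~(\ref{eq:scales}), $\Os(\lambda)=o(1/k)$, $\Omega^{-1/2}=\Os(\lambda)$ and $t_a\varepsilon=\Os(\lambda^{2-2k})$.

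\paragraph{Proof of Lemma 1:}
Consider a dimer with Hamiltonian $-J\sigma_1^z\sigma_2^z-\Gamma(\sigma_1^x+\sigma_2^x)$. The map $i[H,\cdot]$ preserves the real span of $\sigma_1^z$, $\sigma_1^y$, $\sigma_1^x\sigma_2^z$ and $\sigma_1^x\sigma_2^y$. In this basis it is antisymmetric and tridiagonal, with entries $2\Gamma,2J,2\Gamma$ up to signs. Its eigenvalues are $\pm i\omega_+$ and $\pm i\omega_-$, where
\[
\omega_\pm=\sqrt{J^2+4\Gamma^2}\pm J,\qquad \partial_J\omega_+\ge1,\qquad-\partial_J\omega_-\ge\frac{2\Gamma^2}{J^2+4\Gamma^2}.
\]
Since $J_B-J_A\to3/16$, the frequencies of the two dimers are ordered as $\omega_-^B<\omega_-^A<\omega_+^A<\omega_+^B$. Their spacings are at least a constant times $\Gamma^2/(1+\Gamma^2)$. The dimers are thus never in resonance.

Let $H_{AB}$ be the Hamiltonian of the two isolated dimers. The operator $V$ lies in the tensor product of their four-dimensional operator spaces. There $i[H_{AB},\cdot]$ is real and antisymmetric, with eigenvalues $i(\pm\omega^A\pm\omega^B)$. It is therefore invertible, and there is a Hermitian $Y$ with
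\[
i[H_{AB},Y]=V,\qquad\|Y\|=O(1+\Gamma^{-2}).
\]
For $t\le t_1$ we have $\Gamma\ge\lambda$, so $\|\eta Y\|=O(1/\Omega)$. The sixteen coefficients of $Y$ are rational functions of $\Gamma$ of bounded degree, so each has a bounded number of intervals of monotonicity. As $\Gamma(t)$ is monotone, it follows that $\eta\int_0^{t_1}\|\dot Y\|dt=O(1/\Omega)$ as well.

The only terms of $H_q-H_{AB}$ that touch the dimers are a bounded number of weak bonds. Hence $i[H_q,Y]=V+O(\lambda^2\|Y\|)$. For $x=0$ we have $R=0$, and for $x=1$,
\[
R=\eta\int_0^1e^{-i\theta\eta Y}\,i[H_q,Y]\,e^{i\theta\eta Y}d\theta-\eta\,\Theta V\Theta^\dagger+i\dot\Theta\Theta^\dagger .
\]
Each conjugation changes $V$ by $O(\eta\|Y\|)$, and $\eta\le\lambda^2$. Thus $\|R\|\le O(\eta\lambda^2\|Y\|)+\eta\|\dot Y\|$. Finally, Eq.~(\ref{eq:schedule}) and monotonicity give
\[
\eta\lambda^2\int_0^{t_1}(1+\Gamma^{-2})\,dt=O\Big(\xi\varepsilon^{2p-1}\big[1+(M\varepsilon)^{1-2p}\big]\Big)=O(M^{1-2p})+o(1),
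\]
with constants independent of $M$. \hfill$\square$

\paragraph{Proof of Lemma 2:}
We use a local Schrieffer--Wolff transformation \cite{bdl}, as in proofs of asymptotic localization \cite{drh,mll}. Write $H_\Lambda=H^{(0)}(\lambda)$, where
\[
H^{(0)}(z)=H_0-zu\sum_{i\in\Lambda}\sigma_i^x-z^2\sum_{\rm weak}\frac{J_{ij}}{\lambda^2}\sigma_i^z\sigma_j^z
\]
and $H_0$ contains the strong bonds. Any operator decomposes uniquely according to the set $S$ of spins that it flips. Call $S$ allowed if it avoids $Z$ and contains each cluster either entirely or not at all. Otherwise call it forbidden.

Each cluster is connected by strong bonds. So is $\Lambda\setminus G$, which has more than $n$ sites. A forbidden set with $|S|\le n$ therefore has a strong bond on its boundary. By Eq.~(\ref{eq:nonres}), flipping it changes $H_0$ by at least $4^{-n_b}$ in modulus, in every configuration.

{\it Construction.} For $q=1,\dots,n$, let $\Phi_q$ be the forbidden part of the coefficient of $z^q$ in $H^{(q-1)}$. For spin configurations $\zeta,\zeta'$ connected by $\Phi_q$, set
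\[
\langle\zeta|\Xi_q|\zeta'\rangle=\frac{\langle\zeta|\Phi_q|\zeta'\rangle}{H_0(\zeta)-H_0(\zeta')},
\]
and let the other entries vanish. Define $H^{(q)}=e^{z^q\Xi_q}H^{(q-1)}e^{-z^q\Xi_q}$. Since $[\Xi_q,H_0]=-\Phi_q$, the coefficients of $H^{(q)}$ are allowed through order $q$. For real $u$ the $\Xi_q$ are real and antisymmetric, and they vanish at $u=0$. We put $Q=e^{\lambda^n\Xi_n}\cdots e^{\lambda\Xi_1}$.

{\it Locality.} Every coefficient of order $q\ge1$ is a sum of terms of the following kind. Each term has a connected core of at most $q$ sites, flips spins only in the core, and acts only on the core and its neighbors. It flips at most as many spins as it has factors of $u$. If it contains a weak coupling, its core meets $G$.

This holds initially. It is preserved by commutation with $H_0$ and by division by energy differences, since both multiply a term by a function of the flipped spins and their neighbors. It is preserved by commutators, since two terms commute unless their cores overlap or are adjacent. In particular all flip sets in the construction have $|S|\le n$, so the denominators are nonzero. A forbidden term has a core that meets $G\cup Z$. Hence $Q$ acts within distance $2n$ of $G$, in the interior of $\Lambda$.

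{\it Norms.} Let $u$ be complex with $|u|\le2M^p+1$. For $|z|\le r_0=1$ we have $\|H^{(0)}\|\le b_0=O(k^d)$. Estimating matrix entries shows that $\|\Xi_q\|$ is at most $b_1=2^{|\Lambda|}4^{n_b}=e^{O(k^d)}$ times the norm of the coefficient from which it is built.

Suppose that $\|H^{(q-1)}\|\le e^{2(q-1)/n}b_0$ for $|z|\le r_{q-1}$. Cauchy's estimate gives $\|z^q\Xi_q\|\le1/n$ for $|z|\le r_q=r_{q-1}/(e^2nb_0b_1)$, and the induction continues. Thus
\[
r_n^{-n-1}=e^{O(k^{d+2})}=\Os(1),
\]
because $d\ge2$. By Cauchy's estimates in $z$ and $u$, all coefficients through order $n$, all $\Xi_q$, and their first two derivatives in $y\in[0,M]$ are $\Os(1)$. Truncating $H^{(n)}(\lambda)$ after order $n$ leaves a remainder $\Os(\lambda^{n+1})$.

The error $R$ consists of this remainder, of $-x\eta(QVQ^\dagger-V)$, and of $i\dot QQ^\dagger$. The late stage lasts $Mt_a\varepsilon=M\xi/\eta=\Os(\lambda^{2-2k})$. The three contributions to $\int\|R\|dt$ are therefore $\Os(\lambda^3)$, $\Os(\lambda)$ and $\Os(\lambda)$.

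{\it Splitting.} Without weak couplings, the parts $A$, $B$, $C$ and $\Lambda\setminus G$ are decoupled, and the construction acts on each separately. Let $H_{\rm out}$ be the truncated result for $\Lambda\setminus G$. Let $H_G$ be the rest of the truncated $H^{(n)}(\lambda)$. It consists of the three cluster contributions and the terms containing a weak coupling. By locality it acts only on $G\cup Z$. All remaining flips are allowed, so both operators are diagonal on $Z$. \hfill$\square$

\paragraph{Proof of Lemma 3:}
{\it Eight levels.} The operator $H_G-x\eta V$ conserves the shell configuration $\zeta$ and the internal alignment of each cluster. Fix $\zeta$, and consider the eight states with aligned clusters.

By spin-flip symmetry, the contribution of an isolated cluster $X$ is a constant plus a multiple of $\tau_X^x$. Its two eigenvalues agree with those of the exact lowest doublet through order $\Gamma^n$. The multiple therefore starts with the term $-\mu_X\Gamma^{|X|}$ of ordinary degenerate perturbation theory, Eq.~(\ref{eq:mu}). The terms containing a weak coupling are the weak bonds themselves, plus terms of order three and higher. Any such term that flips $C$ has order at least $k+2$. Hence, up to a multiple of the identity,
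\begin{equation}
\frac{H_G}{\lambda^2}=D_\lambda+\Omega^{-1/2}T,\qquad D_\lambda=D+o(1/k),\qquad
T=\Omega^{1/2}\lambda^{k-2}\big[-\mu_Cu^k\tau_C^x+\Os(\lambda)\big].
\label{eq:eight}
\end{equation}
Here $D_\lambda$ conserves $\tau^z_C$, and $T=\Os(1)$ flips it. Both are real, and all estimates hold in $C^2[0,M]$, uniformly in $\zeta$.

Let $\varphi_x=W(x)^\dagger|{+}{+}{+}\rangle$. For the given $\zeta$ we have $W(x)^\dagger PW(x)=|\varphi_x\rangle\langle\varphi_x|$. The average of these two projectors has norm $(1+|\langle\varphi_0|\varphi_1\rangle|)/2$, so we must show that the overlap tends to zero. Up to a phase, the complex conjugate of $\varphi_x$ is the value at $y=M$ of the solution of
\begin{equation}
i\partial_y\varphi=\big(\Omega D_\lambda+\Omega^{1/2}T-x\xi V\big)\varphi,\qquad\varphi(0)=|{+}{+}{+}\rangle .
\label{eq:back}
\end{equation}

{\it Two levels.} In each sector of $\tau_C^z$ the gap of $D$ is at least $2$, while $|F|\le1$. The real sector ground states $\chi_\pm$ of $D_\lambda$ thus lie at least $1/2$ below its other six levels. Project them onto the two lowest levels of $\tilde D=D_\lambda+\Omega^{-1/2}T$ and orthonormalize symmetrically. By first-order perturbation theory, the resulting vectors differ from $\chi_\pm$ by $\Os(\Omega^{-1/2})$. The matrix of $\tilde D$ between them differs from its matrix between the $\chi_\pm$ by $\Os(\Omega^{-1})$. Both estimates hold in $C^2$.

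Complete these two vectors to a moving basis. In it the generator of Eq.~(\ref{eq:back}) is the block-diagonal operator $\Omega\tilde D$ plus terms bounded in $C^1$. Because of the gap, the part connecting the blocks is the commutator of $\tilde D$ with an operator bounded in $C^1$. One integration by parts, as in the adiabatic theorem \cite{kato}, removes it with error $O(1/\Omega)$.

Within the lower block, the terms due to the motion of the basis are $o(1)$, since the $\chi_\pm$ are real, normalized and in different sectors. Up to a phase and an error $o(1)$, the state thus starts from $|+\rangle$ and evolves under
\begin{equation}
\tfrac12\big(\Omega F_\lambda-x\xi v\big)\tau^z+\Omega^{1/2}w\,\tau^x .
\label{eq:two}
\end{equation}
Here $F_\lambda=F+o(1/k)$ and $w=\langle\chi_+|T|\chi_-\rangle+\Os(\Omega^{-1/2})=\Os(1)$, both in $C^1$. The function $F_\lambda$ has a single zero $y_\lambda=y_*+o(1/k)$. Consequently $u(y_\lambda)^k/y_*^{pk}\to1$. Also $\mu_C/\mu_C^*=[1+O(5^{-n_b})]^k\to1$. Equation (\ref{eq:tune}) now gives
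\begin{equation}
2\pi w(y_\lambda)^2/F'(y_*)\to\ln2 .
\label{eq:half}
\end{equation}

{\it The crossing.} Let $U_x(y)$ be the propagator of (\ref{eq:two}), and put $\tau^z(y)=U_0^\dagger\tau^zU_0$. Fix $\nu>0$ and consider the window $|y-y_\lambda|\le\nu\Omega^{-1/2}$.

Outside the window, the generator at $x=0$ is proportional to $\tau^z\cos\alpha+\tau^x\sin\alpha$, where $\alpha=\arctan[2w/(\Omega^{1/2}F_\lambda)]$. This operator commutes with the generator, so in the Heisenberg picture its derivative has norm $|\alpha'|$. Now $|F_\lambda|$ is at least a constant times $|y-y_\lambda|$, and $|w|\le O(1)+\Os(1)|y-y_\lambda|$. Hence, on either side of the window,
\[
\sup|\alpha|+\int|\alpha'|\,dy=O(1/\nu)+\Os\big(\Omega^{-1/2}\ln\Omega\big)=O(1/\nu)+o(1).
\]
So $\tau^z(y)$ is constant on each side up to this error.

Inside the window put $\theta=\Omega^{1/2}(y-y_\lambda)$. The generator in $\theta$ is $\frac12F'(y_*)\theta\,\tau^z+w(y_\lambda)\tau^x+o(1)$, uniformly for $|\theta|\le\nu$. By the Landau--Zener formula \cite{landau,zener}, the probability of staying in $|+\rangle$ under $\frac12a\theta\tau^z+w\tau^x$, from $\theta=-\nu$ to $\nu$, tends to $e^{-2\pi w^2/a}$ as $\nu\to\infty$. By Eq.~(\ref{eq:half}) this limit is $1/2$. Letting first $t_a\to\infty$ and then $\nu\to\infty$, we obtain, for fixed $y$,
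\begin{equation}
\tau^z(y)=\begin{cases}\tau^z+o(1),&y<y_*,\\ \tau^z(M)+o(1),&y>y_*,\end{cases}
\qquad\qquad\langle+|\tau^z(M)|+\rangle=o(1).
\label{eq:pop}
\end{equation}

{\it The phase.} The operator $U_0^\dagger U_1$ is generated by $-\frac12\xi v(y)\tau^z(y)$, which is uniformly bounded. Put $\phi=\xi\int_0^{y_*}v\,dy$, and recall that $\xi\int_{y_*}^Mv\,dy=\pi$. Equation (\ref{eq:pop}) and dominated convergence give
\[
U_0(M)^\dagger U_1(M)=e^{i\pi\tau^z(M)/2}\,e^{i\phi\tau^z/2}+o(1)=i\tau^z(M)\,e^{i\phi\tau^z/2}+o(1).
\]
Therefore $|\langle\varphi_0|\varphi_1\rangle|=|\langle+|\tau^z(M)|+\rangle|+o(1)=o(1)$, uniformly in $\zeta$. \hfill$\square$

\begin{thebibliography}{99}
\bibitem{kirk} S. Kirkpatrick, C. D. Gelatt, and M. P. Vecchi, Science {\bf 220}, 671 (1983).
\bibitem{kn} T. Kadowaki and H. Nishimori, Phys. Rev. E {\bf 58}, 5355 (1998).
\bibitem{farhi} E. Farhi {\it et al.}, Science {\bf 292}, 472 (2001).
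\bibitem{santoro} G. E. Santoro, R. Marto\v{n}\'ak, E. Tosatti, and R. Car, Science {\bf 295}, 2427 (2002).
\bibitem{heim} B. Heim, T. F. R{\o}nnow, S. V. Isakov, and M. Troyer, Science {\bf 348}, 215 (2015); arXiv:1411.5693.
\bibitem{katz} H. G. Katzgraber, F. Hamze, and R. S. Andrist, Phys. Rev. X {\bf 4}, 021008 (2014).
\bibitem{bando} Y. Bando and H. Nishimori, Phys. Rev. A {\bf 104}, 022607 (2021).
\bibitem{king} A. D. King {\it et al.}, Nature {\bf 617}, 61 (2023).
\bibitem{bauza} H. Munoz-Bauza and D. A. Lidar, Phys. Rev. Lett. {\bf 134}, 160601 (2025).
\bibitem{xie} R. Xie, E. Ievlev, and A. Kamenev, arXiv:2611.15351.
\bibitem{knysh} S. Knysh, Nat. Commun. {\bf 7}, 12370 (2016).
\bibitem{amin} M. H. S. Amin and V. Choi, Phys. Rev. A {\bf 80}, 062326 (2009).
\bibitem{akr} B. Altshuler, H. Krovi, and J. Roland, Proc. Natl. Acad. Sci. USA {\bf 107}, 12446 (2010).
\bibitem{dz} J. Dziarmaga, Phys. Rev. B {\bf 74}, 064416 (2006).
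\bibitem{caneva} T. Caneva, R. Fazio, and G. E. Santoro, Phys. Rev. B {\bf 76}, 144427 (2007).
\bibitem{kovacs} I. A. Kov\'acs, N. Shah, and R. Juh\'asz, arXiv:2610.11411.
\bibitem{bernaschi} M. Bernaschi, I. Gonz\'alez-Adalid Pemart\'in, V. Mart\'in-Mayor, and G. Parisi, Nature {\bf 631}, 749 (2024).
\bibitem{brodoloni} L. Brodoloni, G. E. Astrakharchik, S. Giorgini, and S. Pilati, arXiv:2602.20108.
\bibitem{somma} R. D. Somma, D. Nagaj, and M. Kieferov\'a, Phys. Rev. Lett. {\bf 109}, 050501 (2012).
\bibitem{muthu} S. Muthukrishnan, T. Albash, and D. A. Lidar, Phys. Rev. X {\bf 6}, 031010 (2016).
\bibitem{moosavian} A. H. Moosavian, S. S. Kahani, and S. Beigi, Quantum {\bf 6}, 744 (2022).
\bibitem{braida} A. Braida, S. Martiel, and I. Todinca, npj Quantum Inf. {\bf 10}, 40 (2024).
\bibitem{lzs} S. N. Shevchenko, S. Ashhab, and F. Nori, Phys. Rep. {\bf 492}, 1 (2010).
\bibitem{tb} B. M. Terhal and G. Burkard, Phys. Rev. A {\bf 71}, 012336 (2005).
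\bibitem{agp} P. Aliferis, D. Gottesman, and J. Preskill, Quantum Inf. Comput. {\bf 6}, 97 (2006).
\bibitem{bieche} I. Bieche, R. Maynard, R. Rammal, and J. P. Uhry, J. Phys. A {\bf 13}, 2553 (1980).
\bibitem{barahona} F. Barahona, J. Phys. A {\bf 15}, 3241 (1982).
\bibitem{mandra} S. Mandr\`a, H. G. Katzgraber, and C. Thomas, arXiv:1703.00622.
\bibitem{hf} D. A. Huse and D. S. Fisher, Phys. Rev. Lett. {\bf 57}, 2203 (1986).
\bibitem{bdl} S. Bravyi, D. P. DiVincenzo, and D. Loss, Ann. Phys. {\bf 326}, 2793 (2011).
\bibitem{drh} W. De Roeck and F. Huveneers, Commun. Math. Phys. {\bf 332}, 1017 (2014).
\bibitem{mll} B. T. McDonough, M. Lemm, and A. Lucas, arXiv:2510.11831.
\bibitem{kato} T. Kato, J. Phys. Soc. Jpn. {\bf 5}, 435 (1950).
\bibitem{landau} L. D. Landau, Phys. Z. Sowjetunion {\bf 2}, 46 (1932).
\bibitem{zener} C. Zener, Proc. R. Soc. London A {\bf 137}, 696 (1932).
\end{thebibliography}

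\end{document}
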